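\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gal}{\textup{Gal}}
\newcommand{\Br}{\textup{Br}}
\newcommand{\CH}{\textup{CH}}
\newcommand{\Hom}{\textup{Hom}}
\newcommand{\Spec}{\textup{Spec}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\E}{\textup{(E)}}
\newcommand{\UE}{\textup{(UE)}}

\usepackage{hyperref}

\begin{document}

\title[Fibrations over homogeneous spaces]
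{The Brauer--Manin obstruction on varieties fibred over homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Harpaz and Wittenberg proved that the exactness of the global-to-local sequence for Chow groups of 0-cycles passes from the fibres to the total space of a rationally connected fibration over a projective space. We prove a fibration theorem in which the base is any homogeneous space of a connected linear group, with arbitrary stabilizers, or any iterated fibration in such spaces. Nothing is assumed about the degenerate fibres. As a consequence, the conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito holds unconditionally for all iterated fibrations in homogeneous spaces of connected linear groups, and in particular for every triangular system of norm equations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth proper variety over a number field $k$. For a place $v$ of $k$ put $X_v=X\times_kk_v$. Let $\CH'_0(X_v)$ be the Chow group of 0-cycles of $X_v$ when $v$ is finite, and its quotient by the norms from $\bar k_v$ when $v$ is archimedean. Evaluating Brauer classes on local 0-cycles and adding the invariants, one obtains a complex
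$$\varprojlim_n\CH_0(X)/n\to\prod_{v}\varprojlim_n\CH'_0(X_v)/n\to \Hom(\Br(X),\Q/\Z).\leqno\E$$
A conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito predicts that it is always exact, see \cite{CTS81}, \cite{KS86}, \cite{CT95}, and \cite{Wit12} for this formulation. Exactness implies that the Brauer--Manin obstruction accounts for every failure of the Hasse principle and of weak approximation for 0-cycles of degree $1$.

The main tool for this conjecture is the fibration method, which began with Salberger's work on conic bundles over $\P^1$ \cite{Sal88}. For a long time it required restrictions on the degenerate fibres and on the Brauer groups of the smooth ones. Wei \cite{Wei14} and Liang \cite{Lia14} weakened these enough to treat certain equations $N_{K/k}(\mathbf{x})=P(t)$ with $K/k$ bi-cyclic. Harpaz and Wittenberg \cite{HW16} then removed them for rationally connected fibrations over a projective space, over a curve satisfying \E, or over a product of the two. Later they proved the conjecture for all homogeneous spaces of connected linear groups \cite{HW20}, the case of connected stabilizers being due to Liang \cite{Lia13}.

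Much less is available over other bases. Liang \cite{Lia15} considered fibrations over Ch\^atelet surfaces and over homogeneous spaces with connected stabilizers. He assumed either that all fibres are split and most of them satisfy weak approximation, or that the generic fibre has a 0-cycle of degree $1$. A general conic bundle meets neither condition.

In this paper we prove a fibration theorem, with no such restriction, over an arbitrary homogeneous space of a connected linear group (Theorem \ref{main}). The base need not have a rational point, and its stabilizers need not be connected. The theorem can be iterated, so \E\ is exact for every variety built from homogeneous spaces by successive fibrations (Corollary \ref{towers}). This contains the theorem on 0-cycles of \cite{HW20}, which we do not use and of which we obtain a short new proof.

The idea is to run the induction on a property of the base, namely that \emph{the fibration theorem holds over it}. This property is stable under fibrations. It can be checked one prime at a time, and only over fields where the base has local 0-cycles of degree $1$. These three facts reduce every homogeneous space to the projective line, where \cite{HW16} applies. The preliminaries are in \S\ref{prelim}, the proof is in \S\ref{proofsec}, and \S\ref{examples} gives examples.

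\section{Statement of the main result}\label{statement}

A \emph{variety} is a geometrically integral separated scheme of finite type over a field of characteristic $0$. We write $X^c$ for a smooth projective variety birational to $X$. We call $X$ \emph{rationally connected} if $X^c$ is geometrically rationally connected.

Let $k$ be a number field. We say that a $k$-variety $X$ \emph{satisfies} \E\ if this complex is exact for $X^c$. Any other smooth proper model gives the same notion, by the birational invariance of $\CH_0$ and $\Br$. We say that $X$ \emph{satisfies} \UE\ if $X_K$ satisfies \E\ for every finite extension $K/k$.

For $X$ smooth and proper, \emph{the Brauer--Manin obstruction is the only obstruction to weak approximation for 0-cycles of degree $1$} if the following holds. Given a family $(z_v)_v$ of local 0-cycles of degree $1$ orthogonal to $\Br(X)$, an integer $N\geqslant1$ and a finite set $S$ of places, some 0-cycle of degree $1$ on $X$ has the same class as $z_v$ in $\CH_0(X_v)/N$ for all $v\in S$.

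A \emph{rationally connected fibration} is a dominant rational map $X\dashrightarrow Y$ whose generic fibre is a rationally connected variety. After shrinking $Y$ and changing the model of $X$, it becomes a smooth projective morphism all of whose fibres are rationally connected \cite[IV.3]{Kol96}. If $Y$ is rationally connected, then so is $X$ \cite{GHS}. We say that \emph{almost all fibres} have a given birational property if the $k(\theta)$-variety $X_\theta$ has it for all closed points $\theta$ of some dense open subset of $Y$.

A \emph{homogeneous space} is a variety with an action of a connected linear algebraic group that is transitive on geometric points. A \emph{homogeneous tower} over a field $F$ is a variety $Y$ admitting dominant rational maps
$$Y=Y_r\dashrightarrow Y_{r-1}\dashrightarrow\cdots\dashrightarrow Y_0=\Spec(F)$$
such that, for each $i$, the generic fibre of $Y_i\dashrightarrow Y_{i-1}$ is birational to a homogeneous space over $F(Y_{i-1})$. The groups are defined over the fields $F(Y_{i-1})$ and need not come from $F$.

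\begin{thm}\label{main}
Let $Y$ be a homogeneous space, or more generally a homogeneous tower, over a number field $k$. Let $X\dashrightarrow Y$ be a rationally connected fibration. Suppose that one of the following holds for all closed points $\theta$ of a dense open subset of $Y$ and all finite extensions $K/k(\theta)$:
\begin{itemize}
\item[(1)] the Brauer--Manin obstruction is the only obstruction to weak approximation for rational points on $(X_\theta^c)_K$;
\item[(2)] the Brauer--Manin obstruction is the only obstruction to weak approximation for 0-cycles of degree $1$ on $(X_\theta^c)_K$;
\item[(3)] the sequence \E\ is exact for $(X_\theta^c)_K$.
\end{itemize}
Then \E\ is exact for $X^c$, over $k$ and over every finite extension of $k$.
\end{thm}

\begin{rem}\label{credit}
Several ingredients of the proof are borrowed. The passage from degree $1$ to all degrees through $X\times\P^1$ is due to Liang \cite{Lia13}. Sylow subgroups and a transfer argument are used for finite stabilizers in \cite{HW20}. The use of gerbes to compare homogeneous spaces follows Demarche and Lucchini Arteche \cite{DLA}, and the reduction of the structure group to a finite group is modelled on \cite{CGR}.

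When $Y$ is a torus, or is $\GL_n/H$ for a $k$-subgroup $H$, the theorem can also be obtained by combining \cite{HW16} with Linh's descent theorem \cite[Thm.~C]{Linh}. We do not use descent, and we recover a statement of that kind in \S\ref{quot}.
\end{rem}

\begin{rem}\label{limits}
We do not prove the fibration theorem over an arbitrary rationally connected base satisfying \UE; see \S\ref{sha} for one difficulty. Nor do we reach all rationally connected varieties: the method does not apply to a general cubic surface. Also, our hypothesis concerns the fibres over all finite extensions of their residue fields, whereas over $\P^n$ the residue fields suffice \cite{HW16}.
\end{rem}

\begin{cor}\label{towers}
The sequence \E\ is exact for every smooth proper model of a homogeneous tower over $k$. It is also exact for every smooth proper variety fibred over a smooth projective curve $C$, provided that the generic fibre is a homogeneous tower over $k(C)$ and that the Jacobian of $C$ has finite Tate--Shafarevich group.
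\end{cor}

\begin{cor}\label{norms}
Let $K_1,\ldots,K_r$ be arbitrary finite extensions of $k$. Let $\mathbf t$ be a finite set of variables, and let $\mathbf x_i$ be a variable in $K_i$, viewed as $[K_i:k]$ variables over $k$. Choose arbitrary polynomials $P_i\in k[\mathbf t,\mathbf x_1,\ldots,\mathbf x_{i-1}]$. If the scheme
$$N_{K_i/k}(\mathbf x_i)=P_i(\mathbf t,\mathbf x_1,\ldots,\mathbf x_{i-1})\neq0\qquad(1\leqslant i\leqslant r)$$
is non-empty, then it is a variety, and \E\ is exact for its smooth proper models.
\end{cor}

\section{Preliminaries to the proof}\label{prelim}

We recall two known theorems in \S\ref{known} and a transfer argument in \S\ref{transfersec}. In \S\ref{goodsec} we introduce the property on which the induction runs, and in \S\ref{gerbes} we extend it to gerbes. We freely use the moving lemma: a 0-cycle on a smooth variety is rationally equivalent to one supported in any given dense open subset \cite[\S3]{CT05}.

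\subsection{Fibrations over a curve}\label{known}

\begin{thm}[{\cite[Thm.~8.3, Cor.~8.4]{HW16}}]\label{HW}
Let $C$ be a smooth projective curve over $k$ that satisfies \E. Let $X\dashrightarrow C$ be a rationally connected fibration almost all of whose fibres satisfy \E. Then $X$ satisfies \E.
\end{thm}

The projective line satisfies \E\ by class field theory. So does every curve whose Jacobian has finite Tate--Shafarevich group, by a theorem of Saito \cite{Sai89}; see \cite[Rem.~1.1]{Wit12}.

\begin{thm}[{\cite{Lia13}, \cite[Thm.~2.1]{Lia14}}]\label{Liang}
Let $X$ be a smooth projective rationally connected $k$-variety. Suppose that, for every finite extension $K/k$, the Brauer--Manin obstruction is the only obstruction to weak approximation for 0-cycles of degree $1$ on $X_K$. Then $X$ satisfies \UE. The same conclusion holds if the hypothesis is made for rational points.
\end{thm}

This is part (3) of \cite[Thm.~2.1]{Lia14} for the projection $X\times\P^1\to\P^1$, applied over each finite extension of $k$. The geometric hypotheses of that theorem hold because all fibres are geometrically integral and rationally connected. We shall also need the easy converse.

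\begin{lem}\label{converse}
If a smooth proper $k$-variety $X$ satisfies \E, then the Brauer--Manin obstruction is the only obstruction to weak approximation for 0-cycles of degree $1$ on $X$.
\end{lem}

\begin{proof}
Let $(z_v)_v$ be a family of degree $1$ orthogonal to $\Br(X)$. We may assume that $N$ is even. Fix a closed point $P$, of degree $d$. By \E, some global 0-cycle $z$ agrees with $z_v$ in $\CH'_0(X_v)/Nd$ for all $v$. Then $\deg z\equiv1 \pmod{Nd}$, so after adding a multiple of $NP$ we have $\deg z=1$. This cycle approximates $z_v$ modulo $N$ at the finite places. At an archimedean place, $z-z_v$ is the norm of a class of degree $0$ over $\bar k_v$, and such classes are divisible by $N$.
\end{proof}

\subsection{Transfer}\label{transfersec}

If $X'$ is a smooth proper variety over a finite extension $k'$ of $k$, the complex \E\ is the same whether we regard $X'$ as a scheme over $k'$ or over $k$.

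\begin{lem}\label{transfer}
Let $X$ and $X'$ be smooth proper varieties over $k$ and $k'$ respectively. Let $g:X'\to X$ be a $k$-morphism whose generic fibre has a closed point of degree $m$ over $k(X)$. If $X'$ satisfies \E, then the homology of the complex \E\ of $X$ is killed by $m$.
\end{lem}

\begin{proof}
Let $j:Z\to X'$ be a desingularization of the closure of that closed point. Then $h=g\circ j$ is generically finite of degree $m$. Put $s=j_*h^*$. This operator on Chow groups of 0-cycles commutes with field extensions and with norms, and $g_*s=m$.

Let $\beta\in\Br(X')$, and let $\gamma\in\Br(k(X))$ be the corestriction of $j^*\beta\in\Br(k(Z))$. As $Z$ is proper, $j^*\beta$ is unramified at every discrete valuation of $k(Z)$ lying above a codimension $1$ point of $X$. Hence $\gamma$ has no residue on $X$, and $\gamma\in\Br(X)$ by purity. If a local 0-cycle $z_v$ is supported in the open set over which $h$ is finite \'etale, then
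$$\langle\beta,s(z_v)\rangle_v=\langle\gamma,z_v\rangle_v,$$
because corestriction commutes with base change \cite[\S3.8]{CTSk}. By the moving lemma this formula holds for every $z_v$.

Now let $z$ be an element of the middle term of \E\ for $X$, orthogonal to $\Br(X)$. The formula shows that $s(z)$ is orthogonal to $\Br(X')$. So $s(z)$ comes from some $z'\in\varprojlim_n\CH_0(X')/n$, and $mz$ comes from $g_*z'$.
\end{proof}

\subsection{Good bases}\label{goodsec}

\begin{defn}\label{good}
A variety $Y$ over a number field $k$ is \emph{good} if it is rationally connected and has the following property. For every finite extension $K/k$ and every rationally connected fibration $X\dashrightarrow Y_K$ almost all of whose fibres satisfy \UE, the variety $X$ satisfies \E.
\end{defn}

Goodness is a birational property and is preserved by finite extensions of $k$. The hypothesis on $X\dashrightarrow Y_K$ is also preserved by finite extensions, so $X$ in fact satisfies \UE. In particular a good variety satisfies \UE. The point is good, and $\P^1$ is good by Theorem \ref{HW}.

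\begin{prop}\label{compose}
Let $p:Y'\dashrightarrow Y$ be a rationally connected fibration. If $Y$ and almost all fibres of $p$ are good, then $Y'$ is good.
\end{prop}

\begin{proof}
The variety $Y'$ is rationally connected by \cite{GHS}. The hypotheses persist over finite extensions, so it is enough to consider a rationally connected fibration $\pi:X\dashrightarrow Y'$ over $k$ almost all of whose fibres satisfy \UE.

Shrinking $Y'$, we may assume that $\pi$ is smooth and projective with rationally connected fibres, and that all its closed fibres satisfy \UE. Shrinking $Y'$ and $Y$ further, we may assume that $p$ is a smooth surjective morphism with geometrically integral fibres, and that all its closed fibres are good.

The generic fibre of $p\circ\pi$ is a rationally connected fibration over the generic fibre of $p$, so it is rationally connected. Let $\theta\in Y$ be a closed point. Then $X_\theta\to Y'_\theta$ is a rationally connected fibration, and its closed fibres are closed fibres of $\pi$. Since $Y'_\theta$ is good, $X_\theta$ satisfies \UE. Since $Y$ is good, $X$ satisfies \E.
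\end{proof}

\begin{prop}\label{local}
Let $Y$ be a rationally connected $k$-variety. Suppose that $Y_K$ is good for every finite extension $K/k$ such that $Y^c$ has a 0-cycle of degree $1$ over each completion of $K$. Then $Y$ is good.
\end{prop}

\begin{proof}
Again it is enough to consider a rationally connected fibration $X\dashrightarrow Y$ over $k$ almost all of whose fibres satisfy \UE. Choose the models so that it extends to a morphism $X^c\to Y^c$. The variety $X^c$ is rationally connected, and we check the hypothesis of Theorem \ref{Liang} for it.

Let $K/k$ be finite. If $X^c$ has no 0-cycle of degree $1$ over some completion of $K$, there is nothing to approximate. Otherwise $Y^c$ has such 0-cycles over all completions, so $Y_K$ is good. Then $X_K$ satisfies \E, and Lemma \ref{converse} applies.
\end{proof}

\begin{prop}\label{prime}
Let $Y$ be a smooth $k$-variety. Suppose that for every prime $\ell$ there exist
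\begin{itemize}
\item[-] an extension $k'/k$ of degree prime to $\ell$,
\item[-] a smooth good $k'$-variety $Y'$,
\item[-] a morphism $Y'\to Y_{k'}$ whose generic fibre has a closed point of degree prime to $\ell$.
\end{itemize}
Then $Y$ is good.
\end{prop}

\begin{proof}
The variety $Y$ is rationally connected, being geometrically dominated by $Y'$. A scheme with a closed point of degree prime to $\ell$ still has one after any extension of the ground field. Applying this to $\Spec(k')$ and to the generic fibre, we see that the hypothesis persists over finite extensions of $k$. So let $X\dashrightarrow Y$ be a rationally connected fibration over $k$ almost all of whose fibres satisfy \UE. Shrinking $Y$, we may assume that it is smooth and projective with rationally connected fibres, and that all its closed fibres satisfy \UE.

Fix $\ell$ and put $X'=X\times_YY'$. This is a smooth $k'$-variety, and $X'\to Y'$ is a rationally connected fibration. Its closed fibres are obtained from closed fibres of $X\to Y$ by finite extensions of scalars, so they satisfy \UE. As $Y'$ is good, $X'$ satisfies \E.

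The generic fibre of $X'\to X_{k'}$ is a base change of that of $Y'\to Y_{k'}$. Since $[k':k]$ is prime to $\ell$, the generic fibre of $X'\to X$ therefore has a closed point of degree $m_\ell$ prime to $\ell$. Choose a smooth proper compactification of $X'$ that maps to $X^c$. By Lemma \ref{transfer}, the homology of \E\ for $X^c$ is killed by $m_\ell$. The integers $m_\ell$ have no common prime factor, so this homology vanishes.
\end{proof}

\begin{cor}\label{stable}
Goodness is a stable birational invariant. In particular, stably rational varieties are good.
\end{cor}

\begin{proof}
We may assume that $Y$ is smooth. If $Y$ is good, then so is $Y\times\P^1$, by Proposition \ref{compose}. The converse follows from Proposition \ref{prime}.
\end{proof}

\subsection{Gerbes and their models}\label{gerbes}

Let $F$ be a field of characteristic $0$. A \emph{linear gerbe} over $F$ is an algebraic stack $\G$ of finite type over $F$ that becomes isomorphic, over some finite extension $L$, to the classifying stack $BH$ of a linear algebraic group $H$. We call $H$ the \emph{group} of $\G$; it need not be connected.

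A \emph{model} of $\G$ is a non-empty open substack $M$ of a vector bundle over $\G$ such that $M$ is a separated scheme. Geometrically, $M$ is the quotient by $H$ of an open subset of a representation on which $H$ acts freely. So $M$ is a smooth rationally connected variety.

Models exist. Indeed, an embedding $H\subset\GL_n$ gives a generically free representation of $H$ on the space of $n\times n$ matrices, that is, a vector bundle $V$ on $\G_L$. Let $q:\G_L\to\G$ be the projection, which is finite \'etale. Then $V$ is a direct summand of $q^*q_*V$. Hence the total space of $q_*V$ has generically trivial inertia, and it contains a dense open affine scheme.

Let $M$ be a model and $\mathcal Z\to\G$ any morphism of algebraic stacks. Since $\G$ has only one point, $M\to\G$ is surjective. Therefore:
\begin{itemize}
\item[$(\star)$] $\mathcal Z\times_\G M$ is open in a vector bundle over $\mathcal Z$ and meets all its fibres.
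\end{itemize}
If $\mathcal Z$ is a variety, then $\mathcal Z\times_\G M$ is stably birational to $\mathcal Z$. In particular any two models are stably birational. We call a linear gerbe over a number field \emph{good} if one of its models is good. By Corollary \ref{stable}, all its models are then good.

\begin{lem}\label{gerbelem}
Let $\G$ be a linear gerbe over $k$.
\begin{itemize}
\item[(a)] Let $\G'\to\G$ be a morphism of linear gerbes that is surjective on geometric automorphism groups. Suppose that $\G$ is good, and that the gerbe $\G'_y=\G'\times_{\G,y}\Spec(K)$ is good for every finite extension $K/k$ and every $y\in\G(K)$. Then $\G'$ is good.
\item[(b)] Suppose that for every prime $\ell$ there exist an extension $k'/k$ of degree prime to $\ell$, a good linear gerbe $\G'$ over $k'$, and a morphism $\G'\to\G_{k'}$ with the following property: for every field $F\supset k'$, every object of $\G(F)$ lifts to $\G'$ over an extension of $F$ of degree prime to $\ell$. Then $\G$ is good.
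\end{itemize}
\end{lem}

\begin{proof}
In case (a) put $k'=k$. Let $M$ be a model of $\G$ and $M'$ a model of $\G'$, and set
$$W=M'\times_{\G_{k'}}M_{k'}.$$
By $(\star)$, this is a smooth $k'$-variety stably birational to $M'$. The fibre of $W\to M_{k'}$ at a point $y$ is $W_y=M'\times_{\G'}\G'_y$. By $(\star)$ again, $W_y$ is open in a vector bundle over $\G'_y$ and meets all its fibres.

In case (a), $\G'_y$ is a linear gerbe whose group is the kernel of the map on automorphism groups, and $W_y$ is a model of it. So $W\to M$ is a rationally connected fibration with good base and good closed fibres. By Proposition \ref{compose} the variety $W$ is good, hence so is $M'$.

In case (b), $W$ is good. Let $y$ be the generic point of $M_{k'}$. By hypothesis $\G'_y$ has a point over an extension $F'$ of $k'(M)$ of degree prime to $\ell$. This point lifts to $W_y(F')$, because a non-empty open subset of an affine space over an infinite field has rational points. Proposition \ref{prime} shows that $M$ is good.
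\end{proof}

We shall apply (a) to quotient gerbes. The identity component, the unipotent radical and the terms of the derived series of $H$ define normal subgroups of the inertia of $\G$. For such a subgroup $N$, rigidification \cite[App.~A]{AOV} gives a morphism from $\G$ to a linear gerbe with group $H/N$, whose fibres are linear gerbes with group $N$.

\section{Proof of the main theorem}\label{proofsec}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{Liang}, each of the hypotheses (1), (2), (3) implies that almost all fibres satisfy \UE. So we have to show that every homogeneous tower is good.

\medskip
\noindent\emph{Outline of the proof.}
In \emph{Steps} \ref{mu}--\ref{allgerbes} we show that every linear gerbe is good. We begin with $\mu_\ell$, pass to finite groups through Sylow subgroups, and reduce the general case to finite groups. In \emph{Steps} \ref{torsors}--\ref{allhom} we treat torsors and homogeneous spaces, and in \emph{Step} \ref{end} towers. Each step is proved for all number fields at once.

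\begin{step}\label{mu}\emph{Gerbes banded by $\mu_\ell$ are good.}

Let $\alpha\in H^2(k,\mu_\ell)\subset\Br(k)$ be the class of such a gerbe $\G$, and let $M$ be a model. The class $\alpha$ vanishes on $M$. Let $K/k$ be a finite extension such that $M^c$ has a 0-cycle of degree $1$ over every completion of $K$. These 0-cycles can be moved into $M$, so restriction and corestriction show that $\alpha_K$ is everywhere locally trivial. By the Albert--Brauer--Hasse--Noether theorem, $\alpha_K=0$. Then $\G_K\simeq B\mu_\ell$ has the rational model $\mathbb G_m/\mu_\ell$, so $M_K$ is good. By Proposition \ref{local}, $M$ is good.
\end{step}

\begin{step}\label{finite}\emph{Gerbes with finite group are good.}

Such a gerbe $\G$ is described by its fundamental group, an extension of profinite groups
$$1\to H\to \Pi\to\Gal(\bar k/k)\to1$$
with $H$ finite. Open subgroups of $\Pi$ correspond to connected finite \'etale covers of $\G$. Subgroups of $H$ that are normal in $\Pi$ correspond to quotient gerbes.

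Fix a prime $\ell$. Choose a finite quotient $Q$ of $\Pi$ into which $H$ injects and through which the action of $\Pi$ on $\mu_\ell(\bar k)$ factors. Let $Q_\ell$ be a Sylow $\ell$-subgroup of $Q$, and let $\Pi'\subset\Pi$ be its inverse image. Put $H'=H\cap\Pi'$, and let $k'$ be the fixed field of the image of $\Pi'$. Then
$$[k':k]\cdot[H:H']=[\Pi:\Pi']$$
is prime to $\ell$. The subgroup $\Pi'$ defines a gerbe $\G'$ over $k'$ with group $H'$, together with a finite \'etale morphism $\G'\to\G_{k'}$ of degree $[H:H']$. This morphism has the lifting property of Lemma \ref{gerbelem}(b). It remains to show that $\G'$ is good.

An $\ell$-group acts trivially on a group of order $\ell$, so $k'$ contains the $\ell$-th roots of unity. The group $H'$ is a normal subgroup of the $\ell$-group $Q_\ell$, and $\Pi'$ acts on it through $Q_\ell$. Hence there is a chain
$$1=H_0\subset H_1\subset\cdots\subset H_s=H'$$
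of normal subgroups of $\Pi'$ such that each $H_{i+1}/H_i$ has order $\ell$ and trivial $\Pi'$-action. Let $\G_i$ be the gerbe over $k'$ defined by $\Pi'/H_i$. Then $\G_0=\G'$ and $\G_s=\Spec(k')$. The fibres of $\G_i\to\G_{i+1}$ are banded by $\Z/\ell\Z\simeq\mu_\ell$, so they are good by \emph{Step} \ref{mu}. By Lemma \ref{gerbelem}(a) and descending induction on $i$, every $\G_i$ is good.
\end{step}

\begin{step}\label{torus}\emph{Gerbes whose group is a torus are good.}

Such a gerbe $\G$ is banded by a $k$-torus $T$ and has a class $c\in H^2(k,T)$. Choose $n\geqslant1$ with $nc=0$, and let $m$ be the degree of a finite Galois extension splitting $T$. The class $c$ lifts to $H^2(k,T[n])$. This gives a gerbe $\G_1$ banded by $T[n]$ and a morphism $\G_1\to\G$. Let $\G_2$ be the gerbe obtained from $\G_1$ by the inclusion $T[n]\subset T[nm]$. We have morphisms $\G_1\to\G_2\to\G$.

Let $F\supset k$ be a field and $y\in\G(F)$. The fibre $(\G_1)_y$ is a torsor under $T/T[n]$, and $(\G_2)_y$ is the induced torsor under $T/T[nm]$. Identify these two groups with $T$ through multiplication by $n$ and by $nm$ respectively. The projection $T/T[n]\to T/T[nm]$ then becomes multiplication by $m$. By Hilbert's Theorem 90, $m$ kills $H^1(F,T)$. So $(\G_2)_y$ has an $F$-point, that is, $y$ lifts to $\G_2(F)$.

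The gerbe $\G_2$ is good by \emph{Step} \ref{finite}. Lemma \ref{gerbelem}(b), with $k'=k$ for every $\ell$, shows that $\G$ is good.
\end{step}

\begin{step}\label{allgerbes}\emph{All linear gerbes are good.}

Let $\G$ be a linear gerbe with group $H$. Suppose first that $H$ is a vector group. Galois cohomology with coefficients in a vector group vanishes in positive degrees. So $\G$ has an object over $k$, and over any field all its objects are isomorphic. Lemma \ref{gerbelem}(b) applies with $\G'=\Spec(k)$. By Lemma \ref{gerbelem}(a) and the derived series, all gerbes with unipotent group are good.

If the identity component $H^0$ is a torus, then $\G$ is good by Lemma \ref{gerbelem}(a) and \emph{Steps} \ref{finite} and \ref{torus}.

Suppose next that $H^0$ is reductive. Let $\G'$ be the stack of pairs consisting of an object $y$ of $\G$ and a maximal torus of $\underline{\mathrm{Aut}}(y)^0$. Maximal tori are geometrically conjugate, so $\G'$ is a linear gerbe. Its group is the normalizer in $H$ of a maximal torus $T$, whose identity component is $T$. Thus $\G'$ is good by the preceding case. A reductive group over a field $F$ has a maximal torus defined over $F$ \cite[XIV, Thm.~1.1]{SGA3}, so every object of $\G(F)$ lifts to $\G'(F)$. By Lemma \ref{gerbelem}(b), $\G$ is good.

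For general $H$, apply Lemma \ref{gerbelem}(a) to the quotient by the unipotent radical.
\end{step}

\begin{step}\label{torsors}\emph{From torsors to homogeneous spaces.}

Call a connected linear $k$-group $G$ \emph{admissible} if all $G_K$-torsors over $K$ are good, for all finite extensions $K/k$. We claim that every homogeneous space $Y$ of an admissible group $G$ is good.

The quotient stack $\G=[Y/G]$ is a linear gerbe, whose group is a geometric stabilizer. Let $M$ be a model of $\G$; it is good by \emph{Step} \ref{allgerbes}. The morphism $Y\to\G$ is a $G$-torsor, hence so is $Y\times_\G M\to M$. The latter is therefore a rationally connected fibration with good closed fibres. By Proposition \ref{compose}, $Y\times_\G M$ is good. By $(\star)$ it is stably birational to $Y$, which proves the claim.

Two consequences follow.
\begin{itemize}
\item[(i)] A quotient of an admissible group is admissible, since its torsors are homogeneous spaces of the original group.
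\item[(ii)] If $N\subset G$ is a connected normal subgroup, and $N$ and $G/N$ are admissible, then $G$ is admissible. Indeed, for a $G$-torsor $P$, the quotient $P/N$ is a $G/N$-torsor and the fibres of $P\to P/N$ are $N$-torsors. Proposition \ref{compose} applies.
\end{itemize}
\end{step}

\begin{step}\label{allhom}\emph{All homogeneous spaces are good.}

By \emph{Step} \ref{torsors} it suffices to show that every connected linear group is admissible.

Torsors under unipotent groups and under quasi-trivial tori are trivial, and they are rational varieties. So these groups are admissible. Every torus is a quotient of a quasi-trivial torus, hence is admissible by (i).

Let $G$ be semisimple and simply connected. Sending a regular semisimple element to the identity component of its centralizer defines a dominant rational map from $G$ to its variety of maximal tori. This variety is rational \cite[XIV, Thm.~6.1]{SGA3}, and the fibres of the map are dense open subsets of tori. By Proposition \ref{compose}, the variety $G$ is good.

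Now let $P$ be a $G$-torsor, and let $K$ be a finite extension of its field of definition such that $P^c$ has a 0-cycle of degree $1$ over every completion of $K$. By the moving lemma, $P$ has a point over every real completion of $K$. The Hasse principle of Kneser, Harder and Chernousov says that $H^1(K,G)\to\prod_{v\mid\infty}H^1(K_v,G)$ is bijective \cite[Thm.~6.6]{PR}. Hence $P_K\simeq G_K$ is good. By Proposition \ref{local}, $P$ is good. So $G$ is admissible.

A connected reductive group is a quotient of the product of a torus and a semisimple simply connected group. A connected linear group is an extension of a reductive group by a unipotent group. By (i) and (ii), all these groups are admissible.
\end{step}

\begin{step}\label{end}\emph{End of the proof.}

Let $Y=Y_r\dashrightarrow\cdots\dashrightarrow Y_0=\Spec(k)$ be a homogeneous tower. For each $i$, the group, its homogeneous space and the birational map to the generic fibre of $Y_i\dashrightarrow Y_{i-1}$ spread out over a dense open subset of $Y_{i-1}$. Connectedness of the group and transitivity of the action hold on all fibres over a smaller dense open subset. So almost all fibres of $Y_i\dashrightarrow Y_{i-1}$ are birational to homogeneous spaces, and they are good by \emph{Step} \ref{allhom}. The generic fibre is geometrically unirational, hence rationally connected. By Proposition \ref{compose} and induction on $i$, the variety $Y$ is good.
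\end{step}
\end{proof}

\begin{proof}[Proof of Corollary \ref{towers}]
For the first assertion take $X=Y$ in Theorem \ref{main}. For the second, spreading out shows that almost all fibres over $C$ are homogeneous towers. They satisfy \E\ by the first assertion, and Theorem \ref{HW} applies.
\end{proof}

\section{Explicit examples}\label{examples}

\subsection{Systems of norm equations}

Let $Y_i$ be defined by the first $i$ equations and inequations of Corollary \ref{norms}, so that $Y_0$ is the affine space with coordinates $\mathbf t$. Then $Y_i$ is a torsor under the torus $R^1_{K_i/k}\mathbb G_m$ over the open subset $P_i\neq0$ of $Y_{i-1}$. If $Y_r$ is non-empty, it is therefore a smooth variety and a homogeneous tower. This proves Corollary \ref{norms}.

For $r=1$ the corollary is a result of \cite{HW16}, which contains the bi-cyclic cases of \cite{Wei14} and \cite{Lia14}. A typical case with $r=2$ is
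$$N_{K/k}(\mathbf x)=P(t),\qquad y^2-az^2=Q(t,\mathbf x),$$
with $\Gal(K/k)\simeq\Z/n\Z\times\Z/n\Z$ and $P$, $Q$ arbitrary. The fibres over the $t$-line are conic bundles, with arbitrary discriminant, over torsors under $R^1_{K/k}\mathbb G_m$. For $n\geqslant2$ this torus is not stably rational.

The same proof allows the extension $K_i$ to depend on the preceding variables. One may also replace any of the norm forms by the reduced norm of a central simple algebra, or by a non-degenerate quadratic form of rank at least $2$, defined over $k(Y_{i-1})$.

\subsection{Quotients and symmetric powers}\label{quot}

\begin{prop}
Let $G$ be a linear algebraic $k$-group, not necessarily connected, and let $Z\to Y$ be a $G$-torsor, where $Z$ is a smooth rationally connected variety. If the twist of $Z_K$ by every class of $H^1(K,G)$ is good, for every finite extension $K/k$, then $Y$ is good. If all these twists satisfy \E, then $Y$ satisfies \UE.
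\end{prop}

\begin{proof}
Let $M$ be a model of $BG$; it is good by \emph{Step} \ref{allgerbes}. By $(\star)$, the variety $Y\times_{BG}M$ is stably birational to $Y$. Its fibres over $M$ are twists of $Z$. The two assertions follow from Proposition \ref{compose} and from Definition \ref{good} respectively.
\end{proof}

The second assertion is a form of Linh's descent theorem \cite{Linh}. The first gives further bases for the fibration theorem. For example, let $V$ be a homogeneous tower of positive dimension. The twists of $V^n$ under the symmetric group are products of Weil restrictions of base changes of $V$, and these are again homogeneous towers. So all symmetric powers of $V$ are good, and Theorem \ref{main} holds over them.

\subsection{Intersections of two quadrics}

Let $Y\subset\P^6$ be a smooth intersection of two quadrics. Suppose that $Y$ has a 0-cycle of degree $1$ over every completion of a finite extension $K$ of $k$. It then has points over all these completions, by the theorems of Amer--Brumer and Springer. By a recent theorem of Wei, such varieties satisfy the Hasse principle \cite[Thm.~1.1]{Wei26}, so $Y$ has a $K$-point. The pencil of hyperplanes tangent to $Y_K$ at this point makes $Y_K$ birational to a fibration in three-dimensional quadrics over $\P^1$, with smooth generic fibre. Thus $Y_K$ is a homogeneous tower, and $Y$ is good by Proposition \ref{local}.

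By Proposition \ref{compose}, Theorem \ref{main} remains true if such intersections are allowed as generic fibres at any stage of the tower.

\subsection{Locally trivial classes}\label{sha}

Goodness has a consequence about which the sequence \E\ for $Y$ says nothing. Let $Y$ be a smooth projective geometrically rational variety with a rational point $y_0$, and let $T$ be the torus dual to $\mathrm{Pic}(Y_{\bar k})$. Evaluating the universal torsor that is trivial at $y_0$ defines a homomorphism $\rho:\CH_0(Y)\to H^1(k,T)$.

\begin{prop}
If $Y$ is good, every element of $\sha^1(k,T)$ is the image under $\rho$ of a 0-cycle of degree $0$.
\end{prop}

\begin{proof}
Let $\tau\in\sha^1(k,T)$, and let $Z\to Y$ be the twist of the universal torsor by $-\tau$. Its closed fibres are torsors under tori, so they satisfy \UE. Since $Y$ is good, $Z$ satisfies \E. The fibre of $Z$ above $y_0$ has points over all completions, and $\Br(Z^c)$ consists of constant classes by \cite[Thm.~2.1.2]{CTS87}. By Lemma \ref{converse} and the moving lemma, $Z$ has a 0-cycle of degree $1$. Its image $z$ on $Y$ satisfies $\rho(z-y_0)=\tau$.
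\end{proof}

For rational surfaces this conclusion is part of the conjectures of \cite{CTS81}. Here we obtain it for geometrically rational homogeneous towers with a rational point, in every dimension. A proof of the fibration theorem over all rationally connected bases satisfying \UE\ would have to produce such cycles as well.

\end{document}
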